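\documentclass[11pt, a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newtheorem{claim}[equation]{Claim}

\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\dd}[1]{{\rm d}#1}

\title[Real zeroes of Rademacher Taylor series]
{Real zeroes of Rademacher Taylor series with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a central limit theorem for the number of real zeroes of Rademacher
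Taylor series and polynomials, with no regularity assumptions on the non-random
coefficients. For any polynomial of degree $n$ with random signs, the number of
positive zeroes is asymptotically normal once its mean exceeds a fixed power of
$\log n$. We also show that, when no single term is too large, the mean and the
variance are asymptotically the same as for Gaussian multipliers. This extends
to general multipliers with a moment of order greater than two.

The proofs combine the logarithmic integrability theorem of Nazarov, Nishry and
Sodin with a count of double zeroes based on the Riemann--Hurwitz formula.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is about the real zeroes of the random series
\[
F(z)=\sum_{k\ge 0}\xi_k a_k z^k\,.
\]
Here the signs $\xi_k=\pm1$ are independent and uniformly distributed, and
$\{a_k\}$ is an arbitrary real sequence with at least two non-zero terms.
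Polynomials are allowed.

Nazarov, Nishry and Sodin~\cite{NNS2} found the asymptotic distribution of the
complex zeroes of such entire functions without assuming that $\{a_k\}$ behaves
regularly. For the real zeroes, which were the original subject of Littlewood
and Offord~\cite{LO}, only upper bounds seem to have been known in this
generality. We find the mean and the variance of their number up to logarithmic
factors, and prove a central limit theorem and a universality theorem.

\subsection{The Gaussian prediction. Double zeroes as the obstacle}

As in~\cite{NNS2}, let
\[
\sigma_F(r)^2=\sum_{k\ge0}a_k^2r^{2k},\qquad
\mu_F(r)=\max_{k\ge0}|a_k|r^k,\qquad
s_F(r)=\frac{\dd{\log\sigma_F(r)}}{\dd{\log r}}\,.
\]
We fix $0<r_1<r_2$ and a number $n\ge3$ such that $r_2e^{1/n}$ is less than the
radius of convergence and
\begin{equation}\label{eq:n}
s_F\bigl(r_2e^{1/n}\bigr)\le n\,.
\end{equation}
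The number $n$ plays the part of the degree. For a polynomial of degree at most
$n$, condition~\eqref{eq:n} holds with every $r_2$. For an entire function, one
can take $n=3+s_F(er_2)$.

Let $N^+$ and $N^-$ be the numbers of zeroes of $F$, with multiplicities, in
$(r_1,r_2]$ and in $[-r_2,-r_1)$. The letter $N$ stands for either $N^+$ or
$N^++N^-$. A subscript ${\rm G}$ means that the signs are replaced by independent
standard real Gaussian variables. By the Kac--Rice formula (see~\cite{EK}),
\begin{equation}\label{eq:KR}
\cE N^+_{\rm G}=\frac{L}{\pi}\,,\qquad
L=\int_{r_1}^{r_2}\sqrt{\frac{s_F'(r)}{2r}}\ \dd{r}\,.
\end{equation}

Near a given point, $F$ is close to a central group of its terms. So one expects
$N$ to be a sum of weakly dependent local contributions. The difficulty is that
an arbitrarily small term can turn a double zero into two real zeroes or into
none. With Gaussian multipliers, nearly double zeroes are rare. With signs, the
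central group may have an exact multiple zero with probability bounded away from
$0$, and the law of $(F(x),F'(x))$ on small scales depends on the arithmetic of
$x$ and of the $a_k$'s.

We will not estimate that law. Instead, we prove a deterministic fact
(Lemma~\ref{lem:RH}). Suppose that a function with $p\ge1$ zeroes in a disk is
perturbed by $q$ small, geometrically decreasing terms. Then at most $p-1$ of
the $2^q$ choices of their signs can produce a nearly double zero.

\subsection{Fluctuations of the number of real zeroes}

Let $\Phi$ be the standard normal distribution function. The constants $C,c>0$
in the next theorem are numerical.

\begin{theorem}\label{thm1}
For every real sequence $\{a_k\}$ and every $r_1,r_2,n$
satisfying~\eqref{eq:n}, the following holds.

\smallskip\noindent{\rm (i)} If $\Var N>0$, then
\[
\sup_{x\in\bR}\,\Bigl|\cP\Bigl\{\frac{N-\cE N}{\sqrt{\Var N}}\le x\Bigr\}-\Phi(x)\Bigr|
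\le\frac{C\log^{14}n}{\sqrt{\Var N}}\,.
\]

\noindent{\rm (ii)} Both ratios
\[
\frac{\cE N^++1}{L+1}\qquad\text{and}\qquad\frac{\Var N^++1}{\cE N^++1}
\]
lie between $c\log^{-14}n$ and $C\log^{14}n$.

\smallskip\noindent{\rm (iii)} With probability at least $1-n^{-10}$,
\[
|N-\cE N|\le C\sqrt{\cE N+1}\,\log^{15}n\,.
\]
The same statements hold for $N_{\rm G}$.
\end{theorem}

Thus, $N^+$ is asymptotically normal along any family of series with
$\cE N^+/\log^{42}n\to\infty$. Since $N$ is integer-valued, the rate in~(i) is
optimal up to the logarithmic factor. We have not tried to optimize the powers
of $\log n$, but Section~\ref{sect:examples} shows that such factors are needed.
The constants do not depend on $r_1$ and $r_2$, so we may let $r_1\to0$ and, for
polynomials, $r_2\to\infty$.

For entire functions, we get an almost sure estimate with no exceptional set of
radii.

\begin{corollary}\label{cor1}
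Let $F$ be a transcendental entire function, and let $N(r)$ be the number of its
zeroes in $(0,r]$, or in $[-r,r]\setminus\{0\}$. Almost surely, for all
sufficiently large $r$,
\[
|N(r)-\cE N(r)|\le C\sqrt{\cE N(r)+1}\,\log^{15}s_F(er)\,.
\]
\end{corollary}

The quantity $L$ also gives the order of the error in the angular
equidistribution of the complex zeroes. For a polynomial of degree $n$ with
$a_0\ne0$, put
\[
\cD=\sup_{0\le\theta_2-\theta_1<2\pi}\,
\Bigl|\#\{z\colon F(z)=0,\ \theta_1\le\arg z\le\theta_2\}
-\frac{\theta_2-\theta_1}{2\pi}\,n\Bigr|\,.
\]

\begin{corollary}\label{cor2}
Let $n\ge3$, and let $L$ correspond to $r_1=0$, $r_2=\infty$. Then
\[
c\,(L+1)\log^{-14}n\le\cE\cD\le C(L+1)\log^{14}n\,.
\]
\end{corollary}

\subsection{Universality of the mean and of the variance}

The distribution of the multipliers can be forgotten only if many terms take
part in the sum. We measure this by
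\[
\delta=\max_{r_1\le r\le r_2}\frac{\mu_F(r)}{\sigma_F(r)}\,.
\]

\begin{theorem}\label{thm2}
{\rm (i)} Under the assumptions of Theorem~\ref{thm1},
\[
|\cE N-\cE N_{\rm G}|+|\Var N-\Var N_{\rm G}|\le C(L+1)\,\delta^{1/16}\log^{31}n\,.
\]

\noindent{\rm (ii)} Let $F$ be a polynomial of degree at most $n$, and let
$\delta\le1/\log n$. Replace the signs by independent copies of a real random
variable $\chi$ with
\[
\cE\chi=0,\qquad\cE\chi^2=1,\qquad\cE|\chi|^{2+\alpha}<\infty\quad(0<\alpha\le1).
\]
Then the estimate in {\rm (i)} holds with $\delta^{\alpha/16}$ in place of
$\delta^{1/16}$, and part {\rm (i)} of Theorem~\ref{thm1} holds as well. The
constants depend only on $\alpha$ and on the law of $\chi$.
\end{theorem}

If $F$ vanishes identically, we put $N=0$. In either setting of
Theorem~\ref{thm2}, the two theorems together show that
\[
\cE N^+\sim L/\pi,\qquad\Var N^+\sim\Var N^+_{\rm G}\qquad(n\to\infty),
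\]
and that $N^+$ is asymptotically normal, provided only that $L$ and $1/\delta$
exceed a sufficiently large fixed power of $\log n$.

\subsection{Relation to earlier work}

For arbitrary $\{a_k\}$, upper bounds for the number of real zeroes go back to
Littlewood and Offord~\cite{LO}. S\"oze~\cite{Soze} bounded this number, up to a
factor $\log^3n$, by the number of vertices of the Newton--Hadamard polygon. His
proof uses sign flips and Tur\'an's lemma. Claim~\ref{clm:count} below is an
estimate of the same kind.

Asymptotic results have been obtained for particular families of coefficients.
For $a_k=1$, the mean was found by Kac~\cite{Kac} in the Gaussian case and by
Erd\H{o}s and Offord~\cite{EO} for signs, and the central limit theorem is due
to Maslova~\cite{Maslova}. Tao and Vu~\cite{TV} proved the universality of the
mean for the Weyl polynomials, $a_k=(k!)^{-1/2}$, and for the elliptic ones,
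$a_k=\binom nk^{1/2}$. Further regular families were treated in~\cite{DNV,NV2}.
Nguyen and Vu~\cite{NV1} extended Maslova's theorem to coefficients of power
growth. For Weyl polynomials with non-Gaussian multipliers, the variance and the
central limit theorem were obtained only recently, by Aguirre, Nguyen and
Wang~\cite{ANW} and by Aguirre and Nguyen~\cite{AN}.

We borrow several devices from these and related works. The approximation by
central groups of terms is used in~\cite{NNS2}, and logarithmic integrability
was applied to local counts of zeroes in~\cite{DNV}. Replacing zeroes by sign
changes on a grid goes back to~\cite{EO}, and is combined with a reduction to
finitely dependent variables in~\cite{Maslova,NV1}. Lindeberg's replacement and
geometrically decreasing subsequences of terms appear in~\cite{TV}. Michelen and
Yakir~\cite{MY} used a perturbation by remote terms to show that the series with
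$a_k=1$ almost surely has no double zeroes away from the origin. The main new
ingredients are Lemma~\ref{lem:RH} and the resulting localization of $N$ for
arbitrary coefficients.

\subsection{Regular sequences $\{a_k\}$}

In the situations of~\cite{Maslova,NV1} the variance is only of order $\log n$,
and Theorem~\ref{thm1} does not recover those central limit theorems. For the
other two classical ensembles we get the following result. Its elliptic case
appears to be new even for signs.

\begin{corollary}\label{cor3}
Let $N_n$ be the number of non-zero real zeroes of the elliptic or the Weyl
polynomial of degree $n$, with multipliers as in Theorem~\ref{thm2}{\rm (ii)}.
Then $\Var N_n=\Var N_{n,{\rm G}}+O(n^{1/2-c})$, and $N_n$ is asymptotically
normal.
\end{corollary}

Here $\Var N_{n,{\rm G}}$ is asymptotic to a positive multiple of $\sqrt n$. This
is due to Dalmao~\cite{Dalmao} in the elliptic case, and to Do and
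Vu~\cite{DV} in the Weyl case.

\subsection{Series with dominating terms and with hidden terms}\label{sect:examples}

\subsubsection{}
If $a_k=e^{-10k^2}$ for $0\le k\le n$, then each term dominates the sum of the
others on some circle, and all $n$ zeroes are real for every choice of the signs
(cf.~\cite{NNS2}). Hence, the lower bound for the variance in
Theorem~\ref{thm1}(ii) does not extend to $N^++N^-$.

\subsubsection{}
Let $1\le p\le q$ and $n_j=100^{2q+j}$. Consider
\[
F(x)=\sum_{k<2p}\xi_kx^k+\sum_{j=1}^q\xi_{n_j}10^{j-2q}x^{n_j},
\qquad r_1=e^{-2/n_1},\quad r_2=1\,.
\]
Here $n=n_q$, so that $\log n\asymp q$, and $\delta\asymp p^{-1/2}$. On
$[r_1,r_2]$ the first sum is within $4q^2/n_1$ of the integer
$\sum_{k<2p}\xi_k$. If this integer is not $0$, then $N^+=0$. If it is $0$,
which happens with probability $\asymp p^{-1/2}$, then $F(e^{-1/n_j})$ has the
sign of $\xi_{n_j}$ for each $j$. In that case the conditional mean of $N^+$ is
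at least $(q-1)/2$.

For $p=1$, we get $\cP\{N^+=0\}\ge\frac12$ and $\Var N^+\asymp\log^2n$ for large
$q$. So the power $14$ in Theorem~\ref{thm1}(i) cannot be replaced by a number
less than $1$.

For $p=q\to\infty$, we get $\delta\to0$ and $\cE N^+\to\infty$. On the other
hand, $N^+_{\rm G}\le3q$ by Descartes' rule, and $\cP\{N^+_{\rm G}>0\}$ is
exponentially small in $q$. Therefore, $L\to0$. So Theorem~\ref{thm2} also fails
without a logarithmic factor.

\section{Preliminaries}

\subsection{Notation}
\begin{itemize}
\item[$\diamond$]
From now on, $F(z)=\sum\chi_ka_kz^k$, and we treat three cases at once:
(R)~the $\chi_k$ are signs; (G)~they are standard Gaussian variables;
(X)~the setting of Theorem~\ref{thm2}(ii). In cases (R) and (G) we put
$\alpha=1$.

\smallskip
\item[$\diamond$]
$f(w)=F(e^w)$, $\psi(t)=\log\sigma_F(e^t)$, $\phi(t)=\log\mu_F(e^t)$,
$t_*=\log r_1$, and $t^*=\log r_2$. The functions $\psi$ and $\phi$ are convex,
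and $\phi$ is piecewise linear with integer slopes.

\smallskip
\item[$\diamond$]
An index $\nu$ is {\em central} at $t$ if $|a_\nu|e^{\nu t}=e^{\phi(t)}$.

\smallskip
\item[$\diamond$]
$X_t(\theta)=\log|f(t+{\rm i}\theta)|-\psi(t)$.

\smallskip
\item[$\diamond$]
The letters $C,c$ stand for positive constants, not necessarily the same at each
occurrence. In case (X) they may depend on $\alpha$ and on the law of $\chi$.

\smallskip
\item[$\diamond$]
An event is {\em negligible} if its probability is at most $n^{-100}$. In all,
we will discard fewer than $n^{10}$ negligible events.
\end{itemize}

\subsection{Normalization}

We assume that $n$ is large. In cases (R) and (G) this is allowed because
\eqref{eq:n} persists when $n$ increases. In case (X) the statements are trivial
for bounded $n$. The series $F(-z)$ is of the same form as $F$, with the same
$|a_k|$, so whatever we prove about positive zeroes applies to negative ones.

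By~\eqref{eq:n}, $0\le\psi'\le n$ on $(-\infty,t^*+\frac1n]$. Let
$t\le t^*+\frac1{2n}$. Then
\[
|a_k|e^{kt}\le e^{\psi(t+\frac1{2n})-\frac k{2n}}\le2e^{\psi(t)-\frac k{2n}}\,.
\]
Since $e^{2\psi(t)}\le e^{\phi(t)}\sum|a_k|e^{kt}$, it follows that
\begin{equation}\label{eq:basic}
0\le\psi(t)-\phi(t)\le2\log n,\qquad
\nu\le Cn\log n\ \text{ if $\nu$ is central at $t$}.
\end{equation}
By Chebyshev's inequality, outside a negligible event,
$|\chi_k|\le n^{60}(k+1)$ for all $k$. We discard that event. Then
\begin{equation}\label{eq:upper}
\sum_{k\ge0}|\chi_ka_k|e^{kt}\le n^{70}e^{\phi(t)},\qquad t\le t^*+\tfrac1{2n}\,.
\end{equation}

\subsection{Main tools}

We quote three known results. The first is \cite[Corollary~1.2]{NNS1}; see also
\cite[Lemma~1]{NNS2}.

\begin{lemma}[Log-integrability]\label{lem:NNS}
Let $\sum|b_k|^2=1$ and $X(\theta)=\log|\sum\xi_kb_ke^{{\rm i}k\theta}|$. Then,
for $p\ge1$ and $\lambda\ge1$,
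\[
\int_{-\pi}^\pi\cE|X(\theta)|^p\,\dd\theta\le(Cp)^{6p},\qquad
\int_{-\pi}^\pi\cP\{|X(\theta)|>\lambda\}\,\dd\theta\le Ce^{-c\lambda^{1/6}}.
\]
\end{lemma}

The second collects standard consequences of Jensen's formula, Cartan's lemma
and the Borel--Carath\'eodory inequality; see \cite[Lecture~11]{Levin}.

\begin{lemma}\label{lem:Cartan}
Let $u$ be analytic in $\{|\zeta|\le20\}$. Suppose that $|u|\le e^BA$ there, where
$A=\max_{|\zeta|\le1}|u|>0$ and $B\ge1$. Then

\smallskip\noindent{\rm (a)} $u$ has at most $CB$ zeroes in $\{|\zeta|\le2\}$;

\noindent{\rm (b)} $|u|\ge e^{-CB}A$ on some circle $\{|\zeta|=\rho\}$ with
$1<\rho<2$;

\noindent{\rm (c)} the increment of $\arg u$ along any subinterval of $[-1,1]$
free of zeroes is at most $CB$ in absolute value.
\end{lemma}

The third is a special case of \cite[Theorem~2.6]{CS}.

\begin{lemma}[Normal approximation]\label{lem:CS}
Let $(D_l)$ be a finite $1$-dependent sequence of random variables with zero
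means, and let $v=\Var\sum D_l>0$. Then
\[
\sup_x\Bigl|\cP\Bigl\{\sum D_l\le x\sqrt v\Bigr\}-\Phi(x)\Bigr|
\le Cv^{-3/2}\sum\cE|D_l|^3.
\]
\end{lemma}

\section{Several lemmas}

The first lemma is the heart of the argument. All functions in it are analytic
in a neighbourhood of $\overline D$.

\begin{lemma}[Counting double zeroes]\label{lem:RH}
Let $D$ be a Jordan domain, and let $q\ge0$. Suppose that $G_1,\dots,G_{q+1}$ do
not vanish in $\overline D$, and that $|G_{i+1}|\le\frac14|G_i|$ there. Suppose
that $H$ has $p$ zeroes in $D$, and that $|H|\ge2|G_1|$ on $\partial D$.

Call $\e\in\{\pm1\}^q$ {\em unstable} if there is a function $R$, with
$|R|\le|G_{q+1}|$ in $\overline D$, such that
\begin{equation}\label{eq:pert}
H+\e_1G_1+\ldots+\e_qG_q+R
\end{equation}
has a multiple zero in $D$. Then there are at most $\max(p-1,0)$ unstable
vectors.
\end{lemma}

\begin{proof}
By Rouch\'e's theorem, the function~\eqref{eq:pert} has $p$ zeroes in $D$. This
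settles the cases $p\le1$ and $q=0$. We proceed by induction on $q$, assuming
that $p\ge2$.

Put $u=H/G_1$, so that $|u|\ge2$ on $\partial D$. Let $\Delta$ be a disk whose
closure lies in $\{|y|<2\}$ and whose boundary contains no critical values of
$u$. Each component $D'$ of $D\cap u^{-1}(\Delta)$ is compactly contained in $D$,
and it is a Jordan domain by the maximum principle. The map
$u\colon D'\to\Delta$ is proper. If $p(D')$ is its degree, then, by the
Riemann--Hurwitz formula, $D'$ contains exactly $p(D')-1$ critical points of $u$,
counted with multiplicities.

We choose three such disks:
\[
\Delta_{\pm1}=\{|y\pm1|<\rho\},\quad\tfrac12<\rho<\tfrac23,
\qquad\Delta_0=\{|y|<\rho_0\},\quad\tfrac53<\rho_0<2\,.
\]
The degrees of the components over $\Delta_0$ add up to $p$, so these components
contain at most $p-1$ critical points. The disks $\Delta_{\pm1}$ are disjoint and
lie in $\Delta_0$. Therefore,
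\begin{equation}\label{eq:RH}
\sum_{D'}\bigl(p(D')-1\bigr)\le p-1\,,
\end{equation}
where $D'$ runs through the components over both $\Delta_1$ and $\Delta_{-1}$.

At a zero of~\eqref{eq:pert} we have $|u+\e_1|\le\frac13$, so this zero lies in
a component $D'$ over $\Delta_{\e_1}$. The function $H+\e_1G_1$ has $p(D')$
zeroes in $D'$, and $|H+\e_1G_1|=\rho|G_1|\ge2|G_2|$ on $\partial D'$. By the
induction hypothesis, at most $p(D')-1$ vectors $(\e_2,\dots,\e_q)$ allow a
multiple zero in $D'$. It remains to use~\eqref{eq:RH}.
\end{proof}

The other two lemmas come from logarithmic integrability.

\begin{lemma}\label{lem:small}
Let $t\in[t_*,t^*]$. Outside a negligible event, every interval of length
$n^{-3}$ contains a point $\theta$ with $X_t(\theta)\ge-C\log^6n$.
\end{lemma}

\begin{proof}
It suffices to show that, for a fixed interval $\Theta$ of length
$\frac12n^{-3}$, the event $\{\sup_\Theta X_t<-C\log^6n\}$ has probability at
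most $n^{-110}$. In case (R) this follows from Lemma~\ref{lem:NNS} if $C$ is
large. In case (G) one point suffices, because the real or the imaginary part of
$f(t+{\rm i}\theta)e^{-\psi(t)}$ has variance at least $\frac12$.

In case (X), let $\widetilde f$ be an independent copy of $f$, with multipliers
$\widetilde\chi_k$. The square of our probability does not exceed the probability
that
\[
|(f-\widetilde f)(t+{\rm i}\theta)|<2e^{\psi(t)-C\log^6n}\qquad
\text{for all }\theta\in\Theta.
\]
The numbers $a_k^2e^{2kt-2\psi(t)}$ add up to $1$ and do not exceed $\log^{-2}n$.
Hence, at least $\frac12\log^2n$ of them are greater than $1/(4n)$. With
probability at least $1-e^{-c\log^2n}$, we have $|\chi_k-\widetilde\chi_k|\ge c$
for one of these indices. Given all the moduli $|\chi_k-\widetilde\chi_k|$, the
difference $f-\widetilde f$ is then a Rademacher series whose $L^2$-norm in
$\theta$ is at least $cn^{-1/2}e^{\psi(t)}$. We apply Lemma~\ref{lem:NNS} to it.
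\end{proof}

\begin{lemma}\label{lem:moment}
$\cE N^4\le Cn^4$.
\end{lemma}

\begin{proof}
In case (X), $N\le n$. In the other cases, Jensen's formula on the circles of
radii $r_2$ and $r_2e^{1/n}$ gives
\[
\frac Nn\le1+\int_{-\pi}^\pi\bigl(|X_{t^*}|+|X_{t^*+1/n}|\bigr)\frac{\dd\theta}{2\pi}\,.
\]
The right-hand side has a bounded fourth moment. This is Lemma~\ref{lem:NNS} in
case (R). In case (G), $\cE|X_t(\theta)|^4\le C$ for every $\theta$.
\end{proof}

\section{Localization of the number of zeroes}

In this section we show that, with very high probability, $N$ is equal to a sum
of bounded random variables with a short range of dependence.

\subsection{Cells}

The {\em gap} of an interval is the maximum over it of the difference between
the chord of $\phi$ and $\phi$ itself. Starting from the left, we choose
$t_*=t_0<t_1<\ldots<t_K=t^*$ so that each {\em cell} $J_j=(t_j,t_{j+1}]$ has gap
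$2$, except for the last one, whose gap is at most $2$. For $0\le j<K$, let
$\nu_j$ be a central index at $t_j$, and let
\[
g_j(w)=a_{\nu_j}e^{\nu_jw}.
\]
We put $\nu_j=-\infty$ for $j<0$, and $\nu_j=+\infty$ for $j\ge K$.

Let $0\le j\le K-2$. On $J_j$, the chord minus $\log|g_j|$ is an affine function.
It vanishes at $t_j$ and majorizes the chord minus $\phi$. So its value at
$t_{j+1}$, which is $\log|g_{j+1}/g_j|(t_{j+1})$, is at least $2$. Similarly,
$\log|g_j/g_{j+1}|(t_j)\ge2$. Adding these inequalities, we get
\[
(\nu_{j+1}-\nu_j)(t_{j+1}-t_j)\ge4\,.
\]
Thus, the $\nu_j$ increase strictly. By~\eqref{eq:basic}, the construction
terminates with $K\le n^2$, and all cells but the last have length at least
$n^{-2}$. Moreover,
\begin{equation}\label{eq:ladder}
\begin{aligned}
|g_{j+1}(w)|&\le e^{-2}|g_j(w)|&&\text{for }\re w\le t_j,\\
|g_j(w)|&\le e^{-2}|g_{j+1}(w)|&&\text{for }\re w\ge t_{j+1}.
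\end{aligned}
\end{equation}
For $0\le j<K$, estimate~\eqref{eq:upper} at the point $t_j$ gives
\begin{equation}\label{eq:tails}
\begin{aligned}
\sum_{k\ge\nu_j}|\chi_ka_ke^{kw}|&\le n^{70}|g_j(w)|&&\text{for }\re w\le t_j,\\
\sum_{k\le\nu_j}|\chi_ka_ke^{kw}|&\le n^{70}|g_j(w)|&&\text{for }\re w\ge t_j.
\end{aligned}
\end{equation}

\subsection{The middle of a long cell}\label{sect:middle}

Let $J_j'$ be the set of points of $\overline{J_j}$ within distance $300\log n$
of the endpoints. A corner of $\phi$ at distance greater than $4$ from both
endpoints would make the gap greater than $2$. Hence, one index $\nu$ is central
throughout $[t_j+4,t_{j+1}-4]$. If $t\in J_j$ is at distance at least $4+d$ from
both endpoints, then
\[
|a_k|e^{kt}\le e^{\phi(t)-d|k-\nu|}\qquad\text{for all }k.
\]
In case (X) this is impossible for $d\ge2$, since $\delta$ is small. So in that
case $J_j'=\overline{J_j}$. In cases (R) and (G), we have $|\chi_\nu|\ge n^{-110}$
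outside a negligible event. Then, for $\re w\in J_j\setminus J_j'$, the modulus
of the $\nu$th term of $f(w)$ exceeds the sum of the moduli of all other terms.
In particular, $f$ has no zeroes there.

\subsection{The number of zeroes in a cell}

Call an interval $[\tau-h,\tau+h]$ {\em flat} if $\tau\in[t_*,t^*]$,
$h\ge n^{-3}$, $\tau+20h\le t^*+\frac1{2n}$, and
\[
\psi(t)-\psi(\tau)-\psi'(\tau)(t-\tau)\le1\qquad\text{for }|t-\tau|\le20h.
\]
Every interval with $\tau\in[t_*,t^*]$ and $h=n^{-3}$ is flat. To a flat
interval we attach the function
\begin{equation}\label{eq:u}
u(\zeta)=f(\tau+h\zeta)\,e^{-\psi(\tau)-\psi'(\tau)h\zeta}.
\end{equation}
For $|\zeta|\le20$, we have $1\le\cE|u(\zeta)|^2\le e^2$, and \eqref{eq:upper}
gives $|u(\zeta)|\le en^{70}$. By Lemma~\ref{lem:small}, outside a negligible
event,
\begin{equation}\label{eq:good}
u\ \text{satisfies the assumptions of Lemma~\ref{lem:Cartan} with }
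B=C\log^6n,\ A\ge e^{-B}.
\end{equation}

\begin{claim}\label{clm:count}
The set $J_j'$ is covered by $C\log^2n$ flat intervals. If \eqref{eq:good} holds
for each of them, then $f$ has at most $M=\lceil C\log^8n\rceil$ zeroes in $J_j$.
\end{claim}

\begin{proof}
For $\tau\in J_j'$, let $d$ be the larger of $1/n$ and the distance from $\tau$
to the endpoints of $J_j$. The oscillation of $\psi'$ on
$[\tau-\frac d2,\tau+\frac d2]$ is at most $Cd^{-1}\log n$. If $d=1/n$, this
holds because $0\le\psi'\le n$. Otherwise, it holds because $\psi$ is convex and,
by~\eqref{eq:basic}, is within $2+2\log n$ of an affine function on
$[\tau-d,\tau+d]$.

Hence, the interval with centre $\tau$ and $h=cd/\log n$ is flat. The distance
$d$ runs through $O(\log n)$ dyadic ranges, and $O(\log n)$ intervals suffice for
each range. The second assertion follows from Lemma~\ref{lem:Cartan}(a) and
Section~\ref{sect:middle}.
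\end{proof}

\subsection{Removing the remote terms}

Let $m=3\lceil C_1\log^6n\rceil$, where the constant $C_1$ is large compared
with the one in~\eqref{eq:good}. Put
\[
f_j(w)=\sum_{\nu_{j-m}<k<\nu_{j+m}}\chi_ka_ke^{kw}.
\]

\begin{claim}\label{clm:local}
With probability at least $1-n^{-90}$, the functions $f$ and $f_j$ have the same
number of zeroes in $J_j$ for every $j$, and $f(t_j)f_j(t_j)>0$ for
$m\le j<K-m$.
\end{claim}

\begin{proof}
Fix $j$. Cover $J_j'$ by at most $n^4$ flat intervals with $h=n^{-3}$ and with
centres $\tau\in J_j'$. By~\eqref{eq:good} and Lemma~\ref{lem:Cartan}, we may
assume that each $\tau$ is the centre of a disk $D_\tau$, of radius between $h$
and $2h$, such that
\begin{equation}\label{eq:circle}
|f|\ge e^{\psi(\tau)-C\log^6n}\ \text{ on }\partial D_\tau,\qquad
f\text{ has at most }C\log^6n\text{ zeroes in }D_\tau.
\end{equation}
We remove the two tails of the series in turn. Suppose that $j+m<K$, and let
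$T$ be the sum of the terms with $k\ge\nu_{j+m}$. All the disks $D_\tau$ lie in
the half-plane $\Pi=\{\re w\le t_{j+2}\}$.

\smallskip\noindent{\em Step 1: a supply of signs.}
For $j+\frac m3\le i\le j+\frac{2m}3$, we realize the multiplier $\chi_{\nu_i}$
as
\[
\chi_{\nu_i}=\tfrac12(\chi_i'+\chi_i'')\pm V_i,\qquad V_i=\tfrac12(\chi_i'-\chi_i''),
\]
where $\chi_i',\chi_i''$ are independent copies of it, and the sign is
independent and uniform. There is a constant $a>0$ with
$\cP\{a\le|V_i|\le\frac32a\}\ge c$. Outside a negligible event, the inequality
$a\le|V_i|\le\frac32a$ holds for $q\ge cm$ of our indices $i$. Let
$G_1,\dots,G_q$ be the corresponding functions $V_ig_i$, in increasing order of
$i$. Let $\e_1,\dots,\e_q$ be their signs, and put $G_{q+1}=\frac14G_q$.

We condition on everything except these $q$ signs. Then
\[
f=H+\e_1G_1+\ldots+\e_qG_q+T
\]
with fixed functions $H$, $G_i$ and $T$. Since $e^2>6$, estimates
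\eqref{eq:ladder} and~\eqref{eq:tails} show that, in $\Pi$,
\[
|G_{i+1}|\le\tfrac14|G_i|,\qquad|T|\le|G_{q+1}|,\qquad
|G_1(w)|\le Ce^{\psi(\re w)-2m/3}.
\]

\smallskip\noindent{\em Step 2: no multiple zeroes.}
Fix $\tau$. Suppose that \eqref{eq:circle} holds for at least one sign vector,
and take the corresponding disk $D_\tau$. By the choice of $C_1$, we have
$|f|\ge4|G_1|$ on its boundary, while $|f-H|\le\frac43|G_1|$. Hence,
$|H|\ge2|G_1|$ on the boundary, and $H$ has at most $C\log^6n$ zeroes inside.
These properties of $H$ do not involve the signs.

By Lemma~\ref{lem:RH}, there are at most $C\log^6n$ sign vectors for which one of
the functions
\[
f-xT,\qquad0\le x\le1,
\]
has a multiple zero in $[\tau-h,\tau+h]$. Their total probability is at most
$C2^{-q}\log^6n$, so they form a negligible event.

\smallskip\noindent{\em Step 3: no zeroes at the endpoints.}
At an endpoint of $J_j$, the values of $\sum\e_iG_i$ for distinct sign vectors
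differ by at least $\frac43|G_q|>2|G_{q+1}|$. So there is at most one sign vector
for which one of the functions $f-xT$ vanishes there. This event is negligible
as well.

\smallskip
None of the functions $f-xT$ vanishes on $J_j\setminus J_j'$, since the
dominating term from Section~\ref{sect:middle} does not belong to $T$. Thus, all
zeroes of these real-valued functions on $\overline{J_j}$ are simple and
interior. Consequently, their number does not depend on $x\in[0,1]$, and neither
does the sign at $t_j$.

If $j\ge m$, we then remove the terms with $k\le\nu_{j-m}$ in the same way. We
work in the half-plane $\{\re w\ge t_{j-1}\}$, and use the indices
$j-\frac{2m}3\le i\le j-\frac m3$ in decreasing order. If the upper tail has been
removed, we start from $f-T$. This function also satisfies~\eqref{eq:circle},
with the lower bound halved, because $|T|\le\frac12|f|$ on $\partial D_\tau$.
\end{proof}

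\subsection{A sum with a short range of dependence}\label{sect:sum}

Let $Y_j$ be the smaller of $M$ and the number of zeroes of $f_j$ in $J_j$. If
$N=N^++N^-$, we add to it the same quantity for the series $F(-z)$. Put
$S=\sum_jY_j$. By Claims~\ref{clm:count} and~\ref{clm:local}, with probability at
least $1-n^{-80}$, each $Y_j$ equals the contribution of the $j$th cell to $N$.
Since $S\le2KM\le n^3$, Lemma~\ref{lem:moment} gives
\begin{equation}\label{eq:NS}
\cP\{N\ne S\}\le n^{-80},\qquad\cE(N-S)^2\le n^{-20},\qquad
|\Var N-\Var S|\le n^{-5}.
\end{equation}

We split the multipliers into the independent groups
\[
\omega_l=\bigl(\chi_k\colon\nu_{2ml}\le k<\nu_{2m(l+1)}\bigr),\qquad l\in\bZ.
\]
Only finitely many of them are non-empty. Let $Z_l$ be the sum of the $Y_j$ with
$2ml+m\le j<2ml+3m$. Then
\begin{equation}\label{eq:Z}
S=\sum_lZ_l,\qquad Z_l=Z_l(\omega_l,\omega_{l+1}),\qquad0\le Z_l\le\Lambda,
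\end{equation}
where $\Lambda=4mM\le C\log^{14}n$.

\section{Proof of Theorem~\ref{thm1}}

\subsection{}\label{sect:CLT}
We prove part (i) in all three cases. The martingale differences of $S$ with
respect to the sequence $(\omega_l)$ are
\[
D_l=Z_{l-1}-\cE\{Z_{l-1}\,|\,\omega_{l-1}\}+\cE\{Z_l\,|\,\omega_l\}-\cE Z_l\,.
\]
They are orthogonal, their sum is $S-\cE S$, and $|D_l|\le2\Lambda$. Hence,
\[
\sum_l\cE|D_l|^3\le2\Lambda\Var S\,.
\]
Each $D_l$ is a function of $(\omega_{l-1},\omega_l)$, so Lemma~\ref{lem:CS}
applies. It gives the required estimate for $S$, with the right-hand side
$C\Lambda/\sqrt{\Var S}$.

We may assume that $\Var N\ge1$. By~\eqref{eq:NS}, passing from $S$ to $N$ costs
$O(n^{-5})$. This is admissible, since $\Var N\le Cn^2$.

\subsection{}
The upper bounds needed for part (ii) follow from~\eqref{eq:Z}:
\begin{equation}\label{eq:up}
\cE S\le2KM,\qquad\Var S\le3\sum_l\cE Z_l^2\le3\Lambda\,\cE S\,.
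\end{equation}

For the lower bounds, let $N=N^+$, and consider cases (R) and (G), in which the
multipliers are symmetric. Multiplying the groups $\omega_l$ by independent
uniform signs $\e_l$ does not change their joint law. A function and its negative
have the same zeroes, so
\[
Z_l(\e_l\omega_l,\e_{l+1}\omega_{l+1})=Z_l(\omega_l,\e_l\e_{l+1}\omega_{l+1})\,.
\]
The products $\e_l\e_{l+1}$ are independent uniform signs. Conditioning on all
the $\omega_l$, we get
\[
\Var S\ge\frac14\sum_l\cE\bigl(Z_l(\omega_l,\omega_{l+1})-Z_l(\omega_l,-\omega_{l+1})\bigr)^2.
\]

Let $l\ge0$ and $2m(l+2)<K$. There are at least $K/(2m)-2$ such indices. Put
$j=2ml+m$ and $j'=j+2m$. With probability at least $1-n^{-80}$, the variable
$Z_l$ is the number of zeroes of $f$ in $(t_j,t_{j'}]$, and, by
Claim~\ref{clm:local},
\[
(-1)^{Z_l}=\sgn\bigl(f_j(t_j)f_{j'}(t_{j'})\bigr)\,.
\]
Here $f_j(t_j)$ is a linear function of $\omega_l$, and $f_{j'}(t_{j'})$ is a
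linear function of $\omega_{l+1}$. So, with probability at least $1-2n^{-80}$,
the two numbers $Z_l(\omega_l,\pm\omega_{l+1})$ have different parities. Each
such $l$ therefore contributes at least $\frac15$ to $\Var S$ and at least
$\frac13$ to $\cE S$. By~\eqref{eq:NS},
\begin{equation}\label{eq:low}
\min\bigl(\cE N^+,\Var N^+\bigr)+1\ge cK/m\,.
\end{equation}

Estimates \eqref{eq:NS}, \eqref{eq:up} and~\eqref{eq:low} give the bounds for the
second ratio in part~(ii). They also show that both $\cE N^++1$ and
$\cE N^+_{\rm G}+1$ lie between $cK/m$ and $CKM$. In view of~\eqref{eq:KR}, this
gives the bounds for the first ratio, and also
\begin{equation}\label{eq:KL}
K\le Cm(L+1)\,.
\end{equation}

\subsection{}
The variables $Z_l$ with even $l$ are independent, and so are those with odd $l$.
We apply Bernstein's inequality to each of the two sums, using
$\sum\cE Z_l^2\le\Lambda\cE S$. With probability at least $1-n^{-20}$,
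\[
|S-\cE S|\le C\bigl(\sqrt{\Lambda\,\cE S\,\log n}+\Lambda\log n\bigr)\,.
\]
Together with~\eqref{eq:NS}, this proves part (iii). \hfill$\Box$

\section{Proof of Theorem~\ref{thm2}}

The normal approximation in case (X) was proved in Section~\ref{sect:CLT}. It
remains to compare case (R) or (X) with case (G). The cells are non-random, and
we use the same $m$ and $M$ in the two cases being compared.

\begin{claim}\label{clm:TV}
For any $i$ and $j$, the total variation distance between the laws of
$(Y_i,Y_j)$ in the two cases is at most $C\delta^{\alpha/16}\log^3n$.
\end{claim}

Since $\delta\ge n^{-2}$ by~\eqref{eq:basic}, we may ignore events of probability
$O(n^{-80})$. So it suffices to compare the numbers of zeroes of $f$ itself in
$J_i'$ and $J_j'$. Put $\kappa=\delta^{\alpha/8}$.

\subsection{From zeroes to signs}

By the Berry--Esseen inequality with moments of order $2+\alpha$, in all three
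cases,
\begin{equation}\label{eq:BE}
\cP\bigl\{|f(t)|e^{-\psi(t)}\le x\bigr\}\le x+C\delta^\alpha,
\qquad t\in[t_*,t^*],\quad x\ge0.
\end{equation}

Using Claim~\ref{clm:count}, we split $J_i'$ and $J_j'$ into $C\log^2n$ pieces,
each contained in a flat interval $[\tau-h,\tau+h]$. We then split each piece
into at most $C/\kappa$ segments of length at most $\kappa h$.

Fix a piece, and let $u$ be given by~\eqref{eq:u}. Put $U=\max_{[-1,1]}|u''|$.
By Cauchy's formula, $\cE U^2\le C$. Suppose that one of the closed segments
contains two zeroes, counted with multiplicities, or has a zero at an endpoint.
Then, at one of its endpoints $t=\tau+h\zeta$,
\[
|f(t)|e^{-\psi(t)}\le|u(\zeta)|\le\kappa^2U\,.
\]
By~\eqref{eq:BE}, the probability that this happens somewhere in our piece is at
most
\[
\cP\{U>\kappa^{-1/2}\}+C\kappa^{-1}\bigl(\kappa^{3/2}+\delta^\alpha\bigr)
\le C\kappa^{1/2}.
\]

Let $y\in\bR^d$ be the vector of the values $f(t)e^{-\psi(t)}$ at the endpoints
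of all the segments. If $N=N^++N^-$, we include the corresponding values for
$F(-z)$. Then $d\le C\kappa^{-1}\log^2n$. We have shown that, outside an event of
probability $C\kappa^{1/2}\log^2n$, the pair $(Y_i,Y_j)$ is obtained by counting
the sign changes in $y$.

\subsection{Comparing the signs}

We have $y=\sum_k\chi_kv_k$ with non-random vectors $v_k\in\bR^d$ such that
\[
\sum_k|v_k|^2=d,\qquad|v_k|\le\delta\sqrt d\,.
\]
Let $W$ be an independent standard Gaussian vector in $\bR^d$, and let
$\eta=\kappa^2$. By~\eqref{eq:BE},
\[
\cP\{\sgn(y+\eta W)\ne\sgn y\}\le Cd(\eta+\delta^\alpha)\le C\kappa\log^2n\,.
\]

Given a set $\mathcal A\subset\{\pm1\}^d$, put
$\Psi(x)=\cP\{\sgn(x+\eta W)\in\mathcal A\}$. This is the convolution of a
function bounded by $1$ with a Gaussian kernel. Its second and third derivatives
in any unit direction are therefore bounded by $C\eta^{-2}$ and $C\eta^{-3}$,
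with $C$ independent of $d$. Hence, $\Psi(x+v)$ differs from the quadratic Taylor
polynomial of $\Psi$ at $x$ by at most $C(|v|/\eta)^{2+\alpha}$.

We replace the multipliers by Gaussian ones, one at a time, passing to the limit
if there are infinitely many of them. Since the first two moments agree, we get
\[
|\cE\Psi(y)-\cE\Psi(y_{\rm G})|\le C\eta^{-2-\alpha}\sum_k|v_k|^{2+\alpha}
\le C\eta^{-3}d^{3/2}\delta^\alpha\le C\kappa^{1/2}\log^3n\,.
\]
This proves Claim~\ref{clm:TV}.

\subsection{Completing the proof}

We have $0\le Y_j\le2M$, and $Y_i$ and $Y_j$ are independent when $|i-j|\ge2m$.
By Claim~\ref{clm:TV},
\[
|\cE S-\cE S_{\rm G}|+|\Var S-\Var S_{\rm G}|
\le CKmM^2\,\delta^{\alpha/16}\log^3n\,.
\]
By~\eqref{eq:KL}, $KmM^2\le C(L+1)\log^{28}n$. It remains to use~\eqref{eq:NS}.
\hfill$\Box$

\section{Proofs of the corollaries}

\subsection{Proof of Corollary~\ref{cor1}}

Put $n(r)=3+s_F(er)$. This function is continuous and increases to infinity. The
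function $\cE N(r)$ is also continuous, because a Rademacher sum with infinitely
many non-zero terms has no atoms. By Lemma~\ref{lem:moment},
$\cE N(r)\le Cn(r)$.

Mark the points at which $n(r)$ is an integer, and one point for each integer
value of $\cE N(r)$. There are $O(x)$ marked points with $n(r)\le x$. By
Theorem~\ref{thm1}(iii) and the Borel--Cantelli lemma, the required estimate
holds almost surely at all but finitely many marked points. Between two
consecutive marked points, both $n(r)$ and $\cE N(r)$ change by at most $1$,
while $N(r)$ is monotone. \hfill$\Box$

\subsection{Proof of Corollary~\ref{cor2}}

Taking $\theta_1=\theta_2$, we see that $\cD\ge\max(N^+,1)$. So the lower bound
follows from Theorem~\ref{thm1}(ii).

For the upper bound, choose $r_1$ and $r_2$ so that the first term of $F$
dominates the rest for $|z|\le r_1$, and the last term does so for $|z|\ge r_2$.
Lemma~\ref{lem:small} is uniform in $\theta$. Hence, with probability at least
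$1-n^{-90}$, property~\eqref{eq:good} holds for all the functions
$f(w+{\rm i}\theta)$ simultaneously, on all the flat intervals from
Claim~\ref{clm:count}.

By Lemma~\ref{lem:Cartan}(c) and Section~\ref{sect:middle}, the increment of
$\arg F$ along any radial segment $r_1\le|z|\le r_2$ free of zeroes is then
$O(KM)$. The argument principle gives $\cD\le CKM$; sectors with zeroes on their
sides are handled by a slight enlargement. On the remaining event, $\cD\le n$.
Now we use~\eqref{eq:KL}. \hfill$\Box$

\subsection{Proof of Corollary~\ref{cor3}}

Put $n_0=n^{1/10}$, and define $r_1$ and $r_2$ by
\[
s_F\bigl(r_1e^{1/n_0}\bigr)=n_0,\qquad s_F\bigl(r_2e^{-1/n_0}\bigr)=n-n_0\,.
\]
The weights $a_k^2r^{2k}/\sigma_F(r)^2$ form a binomial distribution in the
elliptic case, and its variance is at least $cn_0$ for $r_1\le r\le r_2$. In the
Weyl case, they form a Poisson distribution truncated at $n$, with parameter
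between $cn_0$ and $n(1+C/n_0)$. In both cases, the largest weight is
$O(n_0^{-1/2})$. Thus, $\delta\le Cn^{-1/40}$.

Outside two negligible events, \eqref{eq:upper} and Lemma~\ref{lem:small} give
\[
\max_{|z|=r_1e^{1/n_0}}|F|\le e^{C\log^6n}\max_{|z|=r_1}|F|\,.
\]
The Blaschke factor of the larger disk corresponding to a zero in
$\{|z|\le r_1\}$ has modulus at most $1/\cosh(1/n_0)$ on $\{|z|=r_1\}$. Hence,
there are at most $Cn_0^2\log^6n$ such zeroes. The same argument applied to
$z^nF(1/z)$ bounds the number of zeroes in $\{|z|\ge r_2\}$.

Therefore, $N_n$ differs from $N^++N^-$ by $O(n^{1/5}\log^6n)$ in the mean
square norm. This holds for Gaussian multipliers as well. Since
$L=O(\sqrt n)$ and $\Var N_{n,{\rm G}}\asymp\sqrt n$ \cite{Dalmao,DV}, both
assertions follow from Theorem~\ref{thm2}(ii). \hfill$\Box$

\end{document}
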